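# Unification in $\mathcal{ALC}$ and in the Modal Logic K Is Undecidable

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

Description Logics (DLs) describe an application domain by means of concepts, and their standard inference problems are well understood. Tobies (2001) shows that concept satisfiability remains in PSpace when the basic DL $\mathcal{ALC}$ is extended by counting, inverse roles, and safe role expressions ($\mathcal{ALCQI}b$), or by transitive and inverse roles ($\mathcal{SI}$). He also shows that adding nominals to $\mathcal{ALCQI}$ makes the problem NExpTime-hard, and suggests the loss of the tree model property as the reason.

This paper deals with an inference problem for which the tree model property turns out to give no protection.

### 1.1 Unification of Concepts

*Unification* asks whether two concepts can be made equivalent by substituting concepts for some of their concept names, the *variables*. Baader and Narendran (2001) proposed it as a means to detect redundancies in knowledge bases. For example,
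$$\exists\mathsf{has\_child}.\mathsf{Heiress}\quad\text{and}\quad \exists\mathsf{has\_child}.(\mathsf{Female}\sqcap\mathsf{Rich})$$
become equivalent once $\mathsf{Heiress}$ is suitably defined. In modal logic, non-unifiability is a special case of a classical problem, the *admissibility* of inference rules.

Unification is decidable for the inexpressive DLs $\mathcal{FL}_0$ (Baader & Narendran, 2001) and $\mathcal{EL}$ (Baader & Morawska, 2010). It is also decidable for many modal logics with one transitive relation (Rybakov, 1997; Jeřábek, 2015b) and, without constants, for the logic of one partial function (Balbiani & Tinchev, 2016).

On the negative side, Chagrov (1992) constructed a decidable modal logic with undecidable admissibility. The work closest to ours is by Wolter and Zakharyaschev (2008). They prove unification undecidable in the presence of the universal modality or of nominals, and for $\mathcal{SHI}$ and $\mathcal{SHIQ}$ relative to role hierarchies. All these logics can make global statements.

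For $\mathcal{ALC}$ itself, or its notational variant K (Schild, 1991), decidability has been the best-known open question of the area (see Baader & Ghilardi, 2011). Jeřábek (2015a) showed that K has nullary unification type, and van Gool and Marti (2023) recast modal unifiability as a homomorphism problem. We know of no earlier solution, although this account may miss very recent work.

**Theorem 1.1.** *Unification in $\mathcal{ALC}$ is undecidable, even for concepts with one role name, one variable, and no other concept names. The same holds for every extension of $\mathcal{ALC}$ by further constructors. In particular, unification and admissibility are undecidable for K.*

The theorem covers $\mathcal{ALCQ}$, $\mathcal{ALCQI}$, $\mathcal{ALCQI}b$, and $\mathcal{SI}$, as well as PDL and the modal $\mu$-calculus.

### 1.2 Counting without Number Restrictions

Baader and Sattler (1999) obtain grids from number restrictions on chains of roles. Three at-most restrictions are central: there is at most one successor to the east, at most one to the north, and at most one along east-then-north or north-then-east. In $\mathcal{ALC}$, none of this is expressible.

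We let the *unifier* expose violations of these restrictions. First, we add roles that lead back, so that in a true grid certain paths return to their starting point. On a true grid, no value of a variable $X$ can distinguish the two ends of such a path. Second, we show that a *single* concept, substituted for $X$, can detect every difference between the two ends that is visible to a given finite set of concepts. This set may be arbitrarily large, while the unification problem stays the same.

Using a free predicate to mark a defect is a known idea (Lutz, Walther, & Wolter, 2007; Wolter & Zakharyaschev, 2008). The second step comes from parallel computing. It adapts the deterministic coin tossing of Cole and Vishkin (1986), in the form that Naor and Stockmeyer (1995) use for weak colourings. Our contribution is the observation that this technique can take the place of nominals and the universal modality.

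### 1.3 Outline and Structure of this Paper

- Section 2 defines the inference problems and the domino problem that we reduce.
- Section 3 shows how one concept can do the work of finitely many.
- Section 4 contains the reduction, for several roles and with constants.
- Section 5 derives Theorem 1.1 and then restricts the interpretation of the roles. With constants, unification is undecidable for one reflexive and symmetric role, for one transitive role with its inverse, and for two independent roles under very weak conditions. This classifies the fifteen logics of the modal cube and all their fusions. We also prove that admissibility without constants is undecidable for KD and KT.
- Section 6 summarizes the results.

## 2 Preliminaries

### 2.1 The Basic DL $\mathcal{ALC}$

Concepts of $\mathcal{ALC}$ are built from concept names, $\top$, and $\bot$ using $\neg,\sqcap,\sqcup,\exists R.C$, and $\forall R.C$, where $R$ is a role name. We use $\to$ and $\leftrightarrow$ as abbreviations. Interpretations $\mathcal I=(\Delta^{\mathcal I},\cdot^{\mathcal I})$ and subsumption $\sqsubseteq$ are defined as usual. A concept $C$ is *valid* iff $C^{\mathcal I}=\Delta^{\mathcal I}$ for all $\mathcal I$. When $\mathcal I$ is clear, we write $x\in C$ for $x\in C^{\mathcal I}$. Two elements *agree on* $C$ iff both or neither belong to $C$.

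**Definition 2.1 (Paths).** *Paths* are built from role names and tests $C?$ using composition $\circ$ and union $\cup$. The test $C?$ denotes the identity relation on $C^{\mathcal I}$. We set $\pi^0=\top?$, $\pi^{k+1}=\pi\circ\pi^k$, and $\pi^{\le k}=\pi^0\cup\dots\cup\pi^k$. Restrictions over paths are abbreviations:
$$\begin{aligned}
\exists(C?).D&=C\sqcap D, &\exists(\pi\circ\rho).D&=\exists\pi.\exists\rho.D,\\
\exists(\pi\cup\rho).D&=\exists\pi.D\sqcup\exists\rho.D, &\forall\pi.D&=\neg\exists\pi.\neg D.
\end{aligned}$$
Thus, paths do not take us outside $\mathcal{ALC}$. ⋄

A *frame* is a domain together with an interpretation of the role names. We regard modal formulas as concepts, so a normal modal logic $L$ is a set of concepts that contains the valid ones. A *frame of* $L$ is a frame on which all members of $L$ hold everywhere, however the concept names are interpreted. The frames of $L$ are closed under disjoint unions and bounded morphic images.

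### 2.2 Inference Problems

**Definition 2.2 (Unification, Admissibility).** Concept names are divided into *variables* and *constants*. A *substitution* $\sigma$ replaces variables by concepts. It is a *unifier* of $C$ iff $\sigma(C)$ is valid, and a unifier *in* a logic $L$ iff $\sigma(C)\in L$. *Unification* is the problem of deciding whether a given concept has a unifier.

A rule $C/D$ is *admissible* in $L$ iff every unifier of $C$ in $L$ is a unifier of $D$ in $L$. ⋄

Making $C$ and $D$ equivalent is the same as unifying $C\leftrightarrow D$. If $L$ is consistent, then $C/\bot$ is admissible iff $C$ has no unifier in $L$.

Most of our concepts have a single variable $X$. We then write $C(X)$, and call a concept $U$ a unifier if $C(U)$ is valid. To exclude unifiers, we use a notion that does not depend on the language they are taken from.

**Definition 2.3 (Obstruction).** An interpretation $\mathcal I$ of all names other than $X$ is an *obstruction* for $C(X)$ iff no choice of $X^{\mathcal I}\subseteq\Delta^{\mathcal I}$ yields $C^{\mathcal I}=\Delta^{\mathcal I}$. ⋄

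If $\mathcal I$ is an obstruction, then $C$ has no unifier in any logic that is sound for the frame of $\mathcal I$, whatever constructors the logic offers. Indeed, a unifier $U$ would provide the choice $X^{\mathcal I}=U^{\mathcal I}$.

### 2.3 Domino Systems

**Definition 2.4 (Domino System).** A *domino system* $\mathcal D=(T,H,V,t_0)$ consists of a finite set $T$ of tiles, a tile $t_0\in T$, and relations $H,V\subseteq(T\cup\{\#\})^2$ that both contain $(\#,\#)$. Here, $\#\notin T$ marks an empty position.

A *tiling* is a map $\tau:\mathbb N^2\to T\cup\{\#\}$ with $\tau(0,0)=t_0$ such that, for all $i,j$,
$$(\tau(i,j),\tau(i+1,j))\in H\quad\text{and}\quad(\tau(i,j),\tau(i,j+1))\in V.$$
It is *bounded* iff $\{s\mid\tau(s)\ne\#\}$ is finite and downward closed in the componentwise order. ⋄

The next lemma uses the standard encoding of computations by tilings.

**Lemma 2.5.** *No decidable set contains all domino systems without a tiling and none with a bounded tiling.*

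**Proof.** The deterministic Turing machines that accept the empty input are recursively inseparable from those that reject it. We may assume that a machine $M$ has a one-sided tape, never moves left from cell 0, makes at least one step, and halts only on cell 0.

Write configurations as words over an alphabet $\Gamma$ of tape symbols and state–symbol pairs. A configuration is preceded by $\vdash$ and, if the tape is cut off, followed by $\dashv$. The next content of a cell is a function $\delta(a,b,c)$ of its content $b$ and its neighbours $a,c$.

The tiles are the tuples $(a,b,c,f)$ with $a\in\Gamma\cup\{\vdash\}$, $b\in\Gamma$, $c\in\Gamma\cup\{\dashv\}$, and $f\in\{\text{first},\text{inner},\text{last}\}$. We omit a tuple in each of the following cases:

- $b$ contains the accepting state;
- $b$ contains a head that moves right, and $c={\dashv}$;
- $f=\text{first}$, and $c$ is neither the blank nor $\dashv$;
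- $f=\text{last}$, $a={\vdash}$, and $b$ does not contain the rejecting state.

Let $t_0=(\vdash,(q_0,\text{blank}),\text{blank},\text{first})$, where $q_0$ is the initial state.

Besides $(\#,\#)$, the relation $H$ lets $(a,b,c,f)$ be followed by any tile $(b,c,d,f)$, and by $\#$ if $c={\dashv}$. Besides $(\#,\#)$, the relation $V$ lets $(a,b,c,f)$ be followed by $\#$ if $f=\text{last}$. If $f\ne\text{last}$, it may be followed by any tile $(a',\delta(a,b,c),c',f')$ that has $f'\ne\text{first}$ and has end markers in the same places.

If $M$ rejects, then its computation on a sufficiently long finite tape fills a rectangle and yields a bounded tiling.

Suppose that $M$ accepts and that there is a tiling. Row 0 spells the initial configuration on a finite or infinite tape. If row $j$ spells the $j$th configuration, then its flag is not "last" and the head does not leave the tape. Hence, row $j+1$ spells the next configuration. Eventually the accepting state must occur, for which there is no tile. ∎

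## 3 Comparing Elements with a Single Concept

A concept can test whether an element agrees with its $\pi$-successors on a variable. The obvious way to test agreement on $m$ concepts uses $m$ variables. In our reduction, $m$ will depend on the running time of a Turing machine, so it is unknown when the unification problem is constructed. In this section, we show that one variable suffices.

**Definition 3.1.** For a path $\pi$, a concept $E$, and a finite list $\Phi$ of concepts, let
$$\mathrm{diff}_\pi(E)=(E\sqcap\exists\pi.\neg E)\sqcup(\neg E\sqcap\exists\pi.E),\qquad \mathrm{diff}_\pi(\Phi)=\bigsqcup_{E\in\Phi}\mathrm{diff}_\pi(E).$$
So $x\in\mathrm{diff}_\pi(\Phi)$ iff $x$ disagrees with some $\pi$-successor on some member of $\Phi$. ⋄

### 3.1 Compression

The first lemma is one round of the technique of Cole and Vishkin (1986).

**Lemma 3.2.** *For every path $\pi$ and every list $\Phi=(E_0,\dots,E_{2^k-1})$, there is a list $\Psi$ of $k+1$ concepts with $\mathrm{diff}_\pi(\Phi)\sqsubseteq\mathrm{diff}_\pi(\Psi)$.*

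**Proof.** For an element $x$, let $i(x)$ be the least $i$ with $x\in\mathrm{diff}_\pi(E_i)$, or $0$ if there is none. The property $i(x)=i$ is expressed by a Boolean combination $I_i$ of the concepts $\mathrm{diff}_\pi(E_j)$. Let $\Psi$ consist of $k$ concepts that express the binary digits of $i(x)$, together with
$$B=\bigsqcup_i\,(I_i\sqcap E_i).$$

Let $x\in\mathrm{diff}_\pi(\Phi)$ and $i=i(x)$. Then $x$ has a $\pi$-successor $y$ that disagrees with it on $E_i$. If $i(y)\ne i$, then $x$ and $y$ disagree on one of the digits. If $i(y)=i$, then they disagree on $B$. ∎

Note that $y$ chooses its index by inspecting its own successors, without any knowledge of $x$. This is why no inverse roles are needed.

**Lemma 3.3 (Compression).** *For every path $\pi$ and every finite list $\Phi$, there is a concept $F$, using only names from $\pi$ and $\Phi$, such that*
$$\mathrm{diff}_\pi(\Phi)\sqsubseteq\mathrm{diff}_{\pi^{\le8}}(F).$$

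**Proof.** After padding with $\top$, Lemma 3.2 replaces $m$ concepts by $\lceil\log_2m\rceil+1$ concepts and introduces no new names. This number is less than $m$ whenever $m\ge4$. We may therefore assume that $\Phi$ has exactly three members.

Call $x$ *active* iff $x\in\mathrm{diff}_\pi(\Phi)$. Inactive elements receive the colour $0$. An active element receives the colour in $\{1,\dots,8\}$ that encodes its membership in the three concepts. Each colour is definable by a concept, and every active element has a $\pi$-successor of a different colour. Let $F$ be the concept expressing "there is a $\pi$-successor of smaller colour".

Let $x$ be active, and assume that all elements reachable from $x$ in at most eight $\pi$-steps agree with $x$ on $F$.

- If $x\in F$, then we can take nine consecutive $\pi$-steps from $x$, each decreasing the colour.
- If $x\notin F$, then the differently coloured successor of $x$ has a larger colour, and so it is again active. Repeating this, we can take nine consecutive steps, each increasing the colour.

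Both cases are impossible because there are only nine colours. ∎

### 3.2 Emulating At-Most Restrictions

So far, we have compared an element with its successors. An at-most restriction compares the successors with each other. A path $\beta$ that is meant to lead back reduces the second kind of comparison to the first.

**Lemma 3.4.** *Let $\pi,\beta$ be paths, $E$ a concept, and $x\in\forall\pi.\exists\beta.\top$. Assume that $x\notin\mathrm{diff}_{\pi\circ\beta}(\exists\pi.E)$, and that no $\pi$-successor of $x$ is in $\mathrm{diff}_{\beta\circ\pi}(E)$. Then all $\pi$-successors of $x$ agree on $E$.*

**Proof.** Let $y,z$ be $\pi$-successors of $x$ with $z\in E$, and let $x'$ be a $\beta$-successor of $y$. Since $x\in\exists\pi.E$ and $x'$ is a $(\pi\circ\beta)$-successor of $x$, also $x'\in\exists\pi.E$. Hence, $y$ has a $(\beta\circ\pi)$-successor in $E$, which implies $y\in E$. ∎

## 4 Reducing Domino Problems to Unification

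We construct a concept which demands that $X$ mark a route from every occurrence of the initial tile to a defect. A defect is either a local error or a place where $X$ changes along a path that should be a loop.

So $X$ has two tasks, which it performs on two kinds of elements. On *cells*, it detects broken loops. On *gates*, through which cells reach their neighbours, it marks the route.

**Definition 4.1.** Let $\mathcal D=(T,H,V,t_0)$ be a domino system. We use constants $A_t$ for $t\in T$, a constant $G$ for the gates, and role names $g,e,n,b_1,b_2,b_3$. Define the paths
$$\begin{aligned}
\mathit{east}&=g\circ G?\circ e\circ(\neg G)?,\\
\mathit{north}&=g\circ G?\circ n\circ(\neg G)?,\\
\pi_1&=\mathit{east},\qquad \pi_2=\mathit{north},\qquad \pi_3=(\mathit{east}\circ\mathit{north})\cup(\mathit{north}\circ\mathit{east}),\\
\beta_i&=b_i\circ(\neg G)?\qquad(i=1,2,3),\\
\mathit{loop}&=\textstyle\bigcup_{i=1}^3\big((\pi_i\circ\beta_i)\cup(\beta_i\circ\pi_i)\big).
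\end{aligned}$$
The variable-free concept $\mathit{Ok}$ is the conjunction of the following conditions.

- **(O1)** Exactly one $A_t$ holds.
- **(O2)** For every $t\in T$, we have $A_t\to\forall\mathit{east}.\bigsqcup_{t'\in T,\,(t,t')\in H}A_{t'}$. If $(t,\#)\notin H$, we also have $A_t\to\exists\mathit{east}.\top$. The same holds for $\mathit{north}$ and $V$.
- **(O3)** $\exists(\mathit{east}\circ\mathit{north}).\top\leftrightarrow\exists(\mathit{north}\circ\mathit{east}).\top$.
- **(O4)** $\forall\pi_i.\exists\beta_i.\top$ for $i=1,2,3$.

Finally, let
$$\begin{aligned}
\mathit{Bad}(X)&=\neg\mathit{Ok}\sqcup\mathrm{diff}_{\mathit{loop}^{\le8}}(X),\\
Q(X)&=\mathit{Bad}(X)\sqcup\exists g.(G\sqcap X),\\
C_{\mathcal D}(X)&=\big((\neg G\sqcap A_{t_0})\to Q(X)\big)\ \sqcap\ \big((G\sqcap X)\to\exists(e\cup n).(\neg G\sqcap Q(X))\big).
\end{aligned}$$
The concept $C_{\mathcal D}$ is computable from $\mathcal D$. ⋄

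### 4.1 From Bounded Tilings to Obstructions

**Lemma 4.2.** *If $\mathcal D$ has a bounded tiling, then $C_{\mathcal D}$ has a finite obstruction in which every role is a partial injection.*

**Proof.** Let $\tau$ be a bounded tiling and $S$ its set of non-empty positions. The domain of $\mathcal I$ consists of the cells $s\in S$ and a gate $s'$ for each cell $s$. The constant $G$ holds exactly at the gates, and $A_t$ exactly at the cells $s$ with $\tau(s)=t$. The roles contain the following edges, whenever the target exists:

- $g$ leads from $s$ to $s'$;
- $e$ and $n$ lead from $s'$ to $s+(1,0)$ and $s+(0,1)$, respectively;
- $b_1,b_2,b_3$ lead from $s$ to $s-(1,0)$, $s-(0,1)$, and $s-(1,1)$, respectively.

All roles are partial injections. Since $S$ is downward closed, both halves of $\pi_3$ lead from $s$ to $s+(1,1)$ exactly if this position is in $S$. Thus, each $\pi_i$ is a partial injection with converse $\beta_i$.

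It follows that every cell satisfies $\mathit{Ok}$ and that $\mathit{loop}$ is contained in the identity relation. So no cell satisfies $\mathit{Bad}(X)$, however $X$ is interpreted.

Assume that $C_{\mathcal D}$ holds everywhere for some interpretation of $X$. By the first conjunct, the cell $(0,0)$ satisfies $Q(X)$. If a cell satisfies $Q(X)$, then its gate is in $X$. By the second conjunct, its eastern or northern neighbour then exists and satisfies $Q(X)$. This yields infinitely many cells, a contradiction. ∎

### 4.2 Constructing a Unifier

**Lemma 4.3.** *If $\mathcal D$ has no tiling, then $C_{\mathcal D}$ has a variable-free unifier in $\mathcal{ALC}$.*

**Proof.** By König's lemma, there is an $N$ such that no map on the triangle $\{(i,j)\mid i+j\le N\}$ satisfies the tiling conditions within this triangle.

We regard words over the two letters $\mathit{east},\mathit{north}$ as paths, and set
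$$\Phi_0=\{\exists w.A_t\mid |w|\le N,\ t\in T\},\qquad \Phi=\Phi_0\cup\{\exists\pi_i.E\mid E\in\Phi_0,\ 1\le i\le3\}.$$
Let $F$ be the concept given by Lemma 3.3 for $\mathit{loop}$ and $\Phi$, and let
$$\mathit{Near}=\exists(\mathit{east}\cup\mathit{north})^{\le N}.\mathit{Bad}(F).$$

**Claim 4.4.** $A_{t_0}\sqsubseteq\mathit{Near}$.

Assume that, in some interpretation, $x\in A_{t_0}$ and $x\notin\mathit{Near}$. Call an element *close* iff it is reachable from $x$ by a word of length at most $N$. No close element is in $\mathit{Bad}(F)$. Hence, every close element satisfies $\mathit{Ok}$ and, by the choice of $F$, is not in $\mathrm{diff}_{\mathit{loop}}(\Phi)$. Together with (O4), Lemma 3.4 gives:

> $(*)$ If $y$ and all its $\pi_i$-successors are close, then these successors agree on all concepts in $\Phi_0$.

Define $\mathrm{val}(y,w)=\{t\in T\mid y\in\exists w.A_t\}$. We obtain a tiling of the triangle in three steps.

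1. *If $y$ is reachable from $x$ by $u$ and $|u|+|w|\le N$, then $\mathrm{val}(y,w)$ has at most one element.*

   We use induction on $|w|$. For the empty word, this is (O1). For $w=\mathit{east}\,w'$, the set $\mathrm{val}(y,w)$ is the union of the sets $\mathrm{val}(z,w')$ over the $\mathit{east}$-successors $z$ of $y$. These sets coincide by $(*)$, and they have at most one element by induction. The case of $\mathit{north}$ is the same.

2. *If $|u|+2+|w|\le N$, then $\mathrm{val}(x,u\,\mathit{east}\,\mathit{north}\,w)=\mathrm{val}(x,u\,\mathit{north}\,\mathit{east}\,w)$.*

   Let $y$ be a $u$-successor of $x$. By $(*)$, all $\pi_3$-successors $z$ of $y$ have the same set $\mathrm{val}(z,w)$. By (O3), $y$ has successors along both halves of $\pi_3$ or along neither. Hence, $\mathrm{val}(y,\mathit{east}\,\mathit{north}\,w)=\mathrm{val}(y,\mathit{north}\,\mathit{east}\,w)$. Now take the union over all such $y$.

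3. *The sets $\mathrm{val}(x,w)$ define a tiling of the triangle.*

   For $i+j\le N$, choose a word $w$ with $i$ letters $\mathit{east}$ and $j$ letters $\mathit{north}$. Let $\tau(i,j)$ be the element of $\mathrm{val}(x,w)$, or $\#$ if this set is empty. This is well-defined by Steps 1 and 2, and $\tau(0,0)=t_0$. By (O1), $\tau(i,j)=\#$ iff $x$ has no $w$-successor.

   Let $i+j<N$. There are three cases for the horizontal condition.
   - If some $w$-successor of $x$ has an $\mathit{east}$-successor, then these two elements carry the tiles $\tau(i,j)$ and $\tau(i+1,j)$. They are related by $H$ due to (O2).
   - If $x$ has $w$-successors but none of them has an $\mathit{east}$-successor, then $\tau(i+1,j)=\#$, and $(\tau(i,j),\#)\in H$ due to (O2).
   - If $x$ has no $w$-successor, then both values are $\#$.

   The vertical condition is shown in the same way.

This contradicts the choice of $N$ and proves the claim.

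We now show that
$$U=(\neg G\sqcap F)\ \sqcup\ \big(G\sqcap\exists(e\cup n).(\neg G\sqcap\mathit{Near})\big)$$
is a unifier. On $\neg G$, the concepts $U$ and $F$ coincide, and every $\mathit{loop}$-step ends in $\neg G$. Hence, $\mathit{Bad}(U)$ and $\mathit{Bad}(F)$ coincide on $\neg G$. We use this to verify
$$\neg G\sqcap\mathit{Near}\sqsubseteq Q(U).\tag{$**$}$$

Let $x\in\neg G\sqcap\mathit{Near}$. If $x\in\mathit{Bad}(F)$, then $x\in\mathit{Bad}(U)$ and we are done. Otherwise, a non-empty word of length at most $N$ leads from $x$ to an element of $\mathit{Bad}(F)$. Its first letter passes through a $g$-successor $z\in G$ of $x$, and on to an $(e\cup n)$-successor of $z$ in $\neg G\sqcap\mathit{Near}$. So $z\in G\sqcap U$, and $x\in Q(U)$.

The first conjunct of $C_{\mathcal D}(U)$ is valid by Claim 4.4 and $(**)$. The second is valid by the definition of $U$ and $(**)$. ∎

Lemmas 2.5, 4.2, and 4.3 yield:

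**Theorem 4.5.** *Unification in $\mathcal{ALC}$ with constants, six role names, and one variable is undecidable.*

## 5 Restricting the Roles

The unifier of Lemma 4.3 works in every interpretation, while Lemma 4.2 needs only one finite obstruction. To transfer the result to another logic, it therefore suffices to encode this obstruction in one of its frames.

**Definition 5.1 (Translation).** A *translation* assigns a concept $A^*$ to every constant $A$ and a path $S^*$ to every role name $S$, none of them containing $X$. It extends homomorphically to concepts, with $X^*=X$.

An interpretation $\mathcal J$ *encodes* $\mathcal I$ iff $\Delta^{\mathcal I}\subseteq\Delta^{\mathcal J}$ and, for all $x\in\Delta^{\mathcal I}$,

- $x\in(A^*)^{\mathcal J}$ iff $x\in A^{\mathcal I}$, and
- the $S^*$-successors of $x$ in $\mathcal J$ are exactly its $S$-successors in $\mathcal I$. ⋄

**Lemma 5.2.**

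1. *If $C(U)$ is valid, then so is $C^*(U^*)$.*
2. *If $\mathcal J$ encodes an obstruction for $C$, then $\mathcal J$ is an obstruction for $C^*$.*

**Proof.** Given $\mathcal J$, let $\mathcal J_*$ have the same domain and the same interpretation of $X$, and let it interpret $A$ by $(A^*)^{\mathcal J}$ and $S$ by $(S^*)^{\mathcal J}$. By induction, $(E^*)^{\mathcal J}=E^{\mathcal J_*}$ for all concepts $E$. This proves the first part.

Let $\mathcal J$ encode $\mathcal I$. Choose any $X^{\mathcal J}$ and set $X^{\mathcal I}=X^{\mathcal J}\cap\Delta^{\mathcal I}$. By induction, $E^{\mathcal I}=(E^*)^{\mathcal J}\cap\Delta^{\mathcal I}$ for all $\mathcal{ALC}$-concepts $E$. So $C^*$ fails in $\mathcal J$ wherever $C$ fails in $\mathcal I$. ∎

All translations below are computable from the names that occur in the concept. They do not depend on the obstruction.

### 5.1 A Single Role

**Lemma 5.3.** *From $\mathcal D$, one can compute a concept $C'_{\mathcal D}(X)$ with constants and one role name $R$ such that:*

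- *if $\mathcal D$ has no tiling, then $C'_{\mathcal D}$ has a variable-free unifier in $\mathcal{ALC}$;*
- *if $\mathcal D$ has a bounded tiling, then $C'_{\mathcal D}$ has a finite obstruction in which $R$ is a bipartite undirected graph with a loop added at every element.*

**Proof.** Take fresh constants $O$ and $P_{S,1},P_{S,2},P_{S,3}$ for each of the six role names $S$. Let $C'_{\mathcal D}=C_{\mathcal D}^*$ for the translation that fixes the old constants and sets
$$S^*=R\circ P_{S,1}?\circ R\circ P_{S,2}?\circ R\circ P_{S,3}?\circ R\circ O?.$$

In the obstruction of Lemma 4.2, mark all elements with $O$. Replace each $S$-edge $(x,y)$ by an undirected path $x,u_1,u_2,u_3,y$, where $u_i$ is new and marked with $P_{S,i}$. Finally, add all loops. Apart from the loops, the graph is bipartite, with the old elements and the elements $u_2$ on one side.

From an old element $x$, the path $S^*$ traverses exactly the subdivided $S$-edges that leave $x$. So the graph encodes the obstruction, and both statements follow from Lemmas 4.3 and 5.2. ∎

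Next, we remove the constants.

**Proof of Theorem 1.1.** Let $A_0,\dots,A_{k-1}$ be the constants of $C'_{\mathcal D}$. We translate
$$A_i^*=\exists R.(\exists R^i.\top\sqcap\forall R^{i+1}.\bot),\qquad R^*=R\circ(\exists R^k.\top)?.$$
The concept $(C'_{\mathcal D})^*$ contains no names other than $R$ and $X$.

Extend the obstruction of Lemma 5.3 by a directed chain $c_{k-1}\to\dots\to c_0$ of new elements without loops. Add an edge from an old element $x$ to $c_i$ iff $x\in A_i$. The longest $R$-path from $c_i$ has length $i<k$, whereas every old element has a loop and hence paths of all lengths. So the extension encodes the obstruction.

By Lemma 5.2, $(C'_{\mathcal D})^*$ has a unifier in $\mathcal{ALC}$ if $\mathcal D$ has no tiling, and an obstruction if $\mathcal D$ has a bounded tiling. In every extension of $\mathcal{ALC}$ by further constructors, unifiability thus separates the two sets of Lemma 2.5 and is undecidable. For admissibility, consider the rule $(C'_{\mathcal D})^*/\bot$. ∎

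Recall that KTB is the logic of the reflexive and symmetric frames.

**Theorem 5.4.** *Unification with constants and one variable is undecidable*

1. *for every normal modal logic contained in KTB, and*
2. *for $\mathcal{ALC}$ with one role and its inverse, over every class of frames that contains the finite partial orders. This includes $\mathcal{SI}$ with a single, transitive role, and the tense logics $\mathrm{K4}_t$ and $\mathrm{S4}_t$.*

**Proof.** The first part follows from Lemmas 5.3 and 2.5.

For the second, direct all edges of the bipartite graph from one side to the other and keep the loops. The result is a partial order. It encodes the obstruction under the translation that fixes the constants and sets $R^*=R\cup R^{-1}$. The proof of Lemma 5.2 is unaffected by an inverse role in $R^*$, so Lemma 2.5 applies again. ∎

### 5.2 Two Independent Roles

Let $L_1,L_2$ be normal modal logics for the roles $R_1$ and $R_2$, respectively. Their *fusion* $L_1\otimes L_2$ is the least normal modal logic that contains both. A frame whose $R_i$-part is a frame of $L_i$, for $i=1,2$, is a frame of the fusion.

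**Fact 5.5 (Makinson, 1971).** *Every consistent normal modal logic with one modality has a one-element frame.*

**Theorem 5.6.** *Assume that $L_1$ has a frame in which some element reaches two other elements by directed paths. Assume that $L_2$ has a frame with an edge between distinct elements. Then unification with constants and one variable is undecidable for $L_1\otimes L_2$.*

**Proof.** We assemble the obstruction from three kinds of parts.

- A *fork* is a frame of $L_1$ with three distinct *ports*: one input, and two outputs reachable from it.
- A *join* is a frame of $L_1$ with three distinct ports: two inputs, and one output reachable from both.
- A *wire* is a frame of $L_2$ with a distinguished edge $(s,t)$, where $s\ne t$.

A fork and a wire exist by assumption. To find a join, let $p$ be the input and $q,q'$ the outputs of a fork. If both $q$ and $q'$ reach $p$, then the same frame is a join. Otherwise, say, $q$ does not reach $p$. Glue two copies of the frame along the subframe generated by $q$. This gives a bounded morphic image of their disjoint union, and hence a frame of $L_1$. The two copies of $p$ are distinct and reach $q$, so it is a join.

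Fix a fork, a join, and a wire. Choose $\ell$ such that, in the fork and the join, each output is reachable from each input in at most $\ell$ steps. To *connect* an output to an input, we take a fresh copy of the wire and identify $s$ with the output and $t$ with the input.

A *gadget* consists of five joins, connected to form a binary tree with six free inputs, and five forks, connected to form a binary tree with six free outputs. The output of the last join is connected to the input of the first fork. We call the latter port the *centre*. Every port is marked with its own fresh constant, and all copies of the gadget use the same constants.

Let $\mathcal I$ be the obstruction of Lemma 4.2, and call its role names $S_1,\dots,S_6$. For every element $x$, take a gadget with centre $x$, where $x$ keeps its old constants. For every $S_i$-edge $(x,y)$, connect the $i$th free output of the gadget of $x$ to the $i$th free input of the gadget of $y$. As $S_i$ is a partial injection, no port belongs to two wires.

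Thus, the forks and joins are pairwise disjoint, and so are the wires. On elements outside all forks and joins, interpret $R_1$ as in a one-element frame of $L_1$ (Fact 5.5). Treat $R_2$ likewise on elements outside all wires. Now each $R_i$ is a disjoint union of frames of $L_i$, and we have a frame of $L_1\otimes L_2$.

The translation fixes the old constants. The path $S_i^*$ follows the route from the centre to the $i$th free output, across a wire to an $i$th free input, and on to the centre of that gadget. A move to the port marked $P$ is written $R_1^{\le\ell}\circ P?$ inside a fork or join, and $R_2\circ P?$ across a wire.

No two ports of one part have the same mark, so each move has only its intended target. At an unconnected output, the move across a wire has no target. Hence, we have encoded $\mathcal I$, and the theorem follows from Lemmas 4.3, 5.2, and 2.5. ∎

In particular, the theorem applies to two transitive roles, to two equivalence relations, and to two functional roles.

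The *modal cube* consists of the fifteen logics obtained from K by adding some of the axioms D, T, B, 4, and 5. To classify them, we need two known results.

**Fact 5.7.**

1. *Unification with constants is decidable for K4, KD4, and S4* (Rybakov, 1997; Jeřábek, 2015b).
2. *In every normal extension of K5, there are only finitely many inequivalent formulas over a finite set of names* (Nagle & Thomason, 1985).

**Corollary 5.8.** *Let $L$ be the fusion of $m\ge1$ logics from the modal cube. Unification with constants is decidable for $L$ iff $m=1$ and $L$ contains axiom 4 or axiom 5.*

**Proof.** Every logic of the cube has the universal relation on three elements as a frame. For $m\ge2$, the proof of Theorem 5.6 therefore applies, with all further roles interpreted as the identity.

Let $m=1$. The logics that contain neither 4 nor 5 are K, KD, KT, KB, KDB, and KTB, and Theorem 5.4 covers them. The others are K4, KD4, S4, and six decidable extensions of K5.

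For the extensions of K5, note that all names in a unifier other than the constants of the input can be replaced by $\top$. By Fact 5.7, we can compute representatives of all concepts over these constants, by closing under the constructors until nothing new appears up to equivalence. It remains to try finitely many substitutions. ∎

### 5.3 Admissible Rules without Constants

In KD and KT, the logics of the serial and of the reflexive frames, every concept without concept names is equivalent to $\top$ or $\bot$. Unification without constants is therefore decidable, and the rules $C/\bot$ are of no use. Yet, the conclusion of a rule can force variables to behave like constants.

**Theorem 5.9.** *Admissibility of rules without constants is undecidable for KD and for KT.*

**Proof.** Let $L$ be one of the two logics, and let $A_1,\dots,A_k$ be the constants of the concept $C'_{\mathcal D}$ from Lemma 5.3. Take fresh variables $Z_1,\dots,Z_{k+2}$. Let $\mathit{Sep}$ be the conjunction of the concepts $Z_i\to(\neg Z_j\sqcap\forall R.\neg Z_j)$ for all $i\ne j$. We set
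$$\mathit{In}=\exists R.Z_{k+1}\sqcap\exists R.Z_{k+2},\qquad A_i^*=\exists R.Z_i,\qquad R^*=R\circ\mathit{In}?,$$
and consider the rule
$$\mathit{Sep}\sqcap(C'_{\mathcal D})^*\ \big/\ \neg(\exists R.Z_1\sqcap\dots\sqcap\exists R.Z_{k+2}).$$
By Lemma 2.5, it suffices to prove the following two statements.

*If $\mathcal D$ has no tiling, then the rule is not admissible.*

Let $U$ be a variable-free unifier of $C'_{\mathcal D}$, and let $E_i$ be the conjunction of $Z_i$ and all $\neg Z_j$ with $j\ne i$. First replace $X$ by $U^*$, and then simultaneously replace each $Z_i$ by $E_i\sqcap\forall R.E_i$.

This makes $\mathit{Sep}$ valid because the $E_i$ are pairwise disjoint. It makes $(C'_{\mathcal D})^*$ valid by Lemma 5.2. The substituted conclusion fails at a reflexive element that has, for each $i$, a successor in $E_i$ whose only outgoing edge is a loop.

*If $\mathcal D$ has a bounded tiling, then the rule is admissible.*

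Let $\mathcal I$ be the reflexive obstruction from Lemma 5.3. Assume that $\sigma$ unifies the premise in $L$ but not the conclusion. By Kripke completeness of $L$, some interpretation $\mathcal K$ over a frame of $L$ has elements $y_i\in\sigma(Z_i)$ for all $i$.

Add a disjoint copy of the frame of $\mathcal I$ to $\mathcal K$, interpreting the concept names on it arbitrarily. From each $x\in\Delta^{\mathcal I}$, add edges to $y_{k+1}$, to $y_{k+2}$, and to those $y_i$ with $x\in A_i^{\mathcal I}$. The result is again based on a frame of $L$. No new edge starts in $\mathcal K$, so still $y_i\in\sigma(Z_i)$.

Let $\mathcal J$ be obtained by reinterpreting each variable as the extension of its image under $\sigma$. Then the premise holds everywhere in $\mathcal J$.

By $\mathit{Sep}$, the $Z_i$ are pairwise disjoint and all disjoint from $\mathit{In}$. The elements of $\Delta^{\mathcal I}$ satisfy $\mathit{In}$, so they belong to no $Z_i$. Each $y_i$ belongs to $Z_i$, to no other $Z_j$, and not to $\mathit{In}$. Hence, $\mathcal J$ encodes $\mathcal I$. By Lemma 5.2, $(C'_{\mathcal D})^*$ fails somewhere in $\mathcal J$, a contradiction. ∎

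## 6 Summary

**Description Logics.** Unification is undecidable for $\mathcal{ALC}$ with one role, one variable, and no constants, and further constructors cannot restore decidability. There is also no computable bound on the role depth needed for an $\mathcal{ALC}$-unifier, since such a bound would allow exhaustive search.

For the DLs between $\mathcal{ALC}$ and $\mathcal{SHIQ}$ over a fixed non-empty set of role names, the picture for unification with constants is now complete. If there is only one role, it is transitive, and inverses are unavailable, then the logic is K4 and the problem is decidable. (Recall that $\mathcal{SHIQ}$ does not count along transitive roles.) All other cases are undecidable by Theorems 1.1, 5.4, and 5.6.

**Modal Logics.** Corollary 5.8 settles unification with constants for the modal cube and its fusions. In particular, the problem is undecidable for the epistemic logic of two agents, $\mathrm{S5}\otimes\mathrm{S5}$, although it is decidable for one agent. Admissibility without constants is undecidable for K, KD, and KT.

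**An Open Question.** For KB, KDB, KTB, and $\mathrm{S5}\otimes\mathrm{S5}$, we have shown admissibility to be undecidable only for rules with constants. The proof of Theorem 5.9 attaches new predecessors to an element without changing the concepts it satisfies, and this fails for symmetric roles. We leave the constant-free problem for these logics open.
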